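\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\title{On closed timelike extremal hypersurfaces without singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider timelike weakly extremal hypersurfaces of class $C^1$ in the Minkowski space $\R^{1+n}$, with compact time slices. For $n=2$ they are known to degenerate in finite time. We prove that this fails for every $n\ge 8$: there are embedded examples which exist for all times, are timelike at every point, and are periodic in time. For even $n$ they can be taken arbitrarily close to a round sphere at rest. These examples come from a theorem of Nash--Kuiper type for the extremal hypersurface equation.
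\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with timelike extremal hypersurfaces of $\R^{1+n}$ whose time slices are compact. They model closed relativistic membranes and, in a scaling limit, domain walls \cite{Neu,BNO1}. A basic question is whether such a membrane can avoid singularities forever.

When $n=2$ it cannot, as shown by Nguyen and Tian \cite{NT}. Jerrard, Novaga and Orlandi \cite{JNO} obtained the same conclusion for weak solutions of class $C^1$, estimated the size of the singular set, and asked whether their results have analogues for higher-dimensional surfaces. The codimension matters here: globally smooth closed strings exist in $\R^{1+3}$ \cite{NT,JNO}, and closed membranes in high codimension which never collapse go back to \cite{HN}. For hypersurfaces with $n\ge3$, the results known to us all point towards singularity formation. Wong \cite{W} ruled out global solutions in an axially symmetric class, and the formal and numerical studies \cite{EHHS,BP} find swallowtails and cuspidal edges. The global existence theorems, such as \cite{Bre,Li}, concern noncompact slices.

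Our main result is that, in the $C^1$ setting of \cite{JNO}, the singularity theorem is false in every dimension $n\ge8$. We construct embedded weakly extremal hypersurfaces of class $C^1$, with compact slices, which are everywhere timelike and periodic in time. They are critical for the area under all variations, so that they conserve energy and momentum and define stationary varifolds of multiplicity one in the sense of \cite{BNO1,BNO2}. If $n$ is even, all their slices can be confined to an arbitrarily thin spherical shell. More generally, we show that every embedded \emph{subsolution} is a uniform limit of $C^1$ extremal embeddings. We make no claim of regularity beyond $C^1$. The problem for smooth hypersurfaces, and the dimensions $3\le n\le7$, are not settled here.

An immersion is extremal when it is both harmonic and isometric for some Lorentzian metric $h$. We start from a map which is harmonic but strictly short, and we make it isometric by the corrugations of Nash and Kuiper \cite{Na,Ku}, using phases which are null for $h$. The main difficulty is to keep the map harmonic. A corrugation with compactly supported amplitude violates the transport law of the wave equation, and no small change of the map repairs this. We therefore superimpose a pattern of very shallow waves, which makes the hypersurface infinitesimally rigid at the scale of the wavelength. A rigid hypersurface can bear any small balanced load with a small internal stress, and this allows us to remove the error exactly by a small change of $h$.

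Several ingredients are borrowed. That fine ripples alter the effective equation of motion was observed by Neu \cite{Neu}; see \cite{Br,BHNO} for strings. The use of subsolutions to produce continuous solutions of an evolution equation follows De Lellis and Sz\'ekelyhidi \cite{DS}. The rigidity is the infinitesimal form of the Beez--Killing theorem (see \cite{DR}), and we invert the adjoint operator by a differential operator, in the spirit of \cite{Gr}. The shallow waves are chosen by the colouring method of Donaldson \cite{Do}. Our subsolutions are held up by a circulating current, like the vortons of \cite{DSh}.

In Section \ref{S:2} we define subsolutions and state the approximation theorem, from which the examples are derived in Section \ref{S:3}. Sections \ref{S:4} and \ref{S:5} contain the two operations used in the iteration, which is carried out in Section \ref{S:6}.

\section{Extremal hypersurfaces and subsolutions}\label{S:2}

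Fix $n\ge3$, a period $T>0$, and a closed connected orientable manifold $\Sigma$ of dimension $n-1$. We equip $\M:=(\R/T\Z)\times\Sigma$ with a product Riemannian metric, to which norms, distances, integrals and divergences refer. A dot denotes the Minkowski product, $e_0$ is the unit time vector, and $A:B=A^{ab}B_{ab}$.

By a \emph{cylinder} we mean a map $X:\R\times\Sigma\to\R^{1+n}$ such that $X-te_0$ is $T$-periodic in $t$. We also regard it as a map from $\M$ to $\R^{1+n}/T\Z e_0$, and we call it an embedding if this map is one. We write $X_a=\partial_aX$ and $g_{ab}=X_a\cdot X_b$. When $g$ is Lorentzian, $N$ is the unit normal and $k$ the second fundamental form.

A symmetric form on $T\M$ is \emph{admissible} if it is Lorentzian and positive on $T\Sigma$. To an admissible metric $h$ we associate the tensor
\[
S=\sqrt{-h}\;h^{-1},
\]
where $\sqrt{-h}$ is the density of its volume form. Since $|\det S|=(\sqrt{-h})^{n-2}$, the map $h\mapsto S$ is a local diffeomorphism. A smooth pair $(X,h)$ is \emph{harmonic} if $g$ and $h$ are admissible and
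\begin{equation}\label{harm}
\dv(S\,dX)=0 .
\end{equation}
A cylinder of class $C^1$ is \emph{weakly extremal} if $g$ is Lorentzian and \eqref{harm} holds in distributions with $h=g$. This says that the Minkowskian area is stationary under all compactly supported $C^1$ variations. Finally, we set
\[
\tau:=\tr_h(h-g),
\]
and we call \emph{subsolution} a harmonic pair such that $h-g$ is positive definite and $\tau=0$.

\begin{theorem}\label{thm:h}
Assume that $\Sigma$ is covered by $\nu$ parallelizable open sets, and that $n\ge2\nu+6$. Let $(X_0,h_0)$ be a subsolution such that $X_0$ is an embedding. Then for every $\eps>0$ there exists a weakly extremal embedding $X$ of class $C^1$, with admissible induced metric $g$, such that
\[
\sup|X-X_0|+\sup|g-h_0|\le\eps .
\]
\end{theorem}

We shall use two elementary facts. First, let $g<h$ be admissible. Then every form between them is admissible. Moreover every nonzero $h$-null covector $\xi$ is $g$-spacelike, because its kernel contains the $g$-timelike vector $h^{-1}\xi$.

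Second, $\sqrt{-h}\,\tau=n|\det S|^{1/(n-2)}-S:g$. Hence, if $g$ is fixed and $h'$ corresponds to $S+\sqrt{-h}\,A$, then
\begin{equation}\label{expand}
\sqrt{-h'}\,\tau'=\sqrt{-h}\,\big(\tau+A:\ell-\mathcal Q(A)+O(|A|^3)\big),
\end{equation}
where
\[
\ell=\frac n{n-2}h-g,\qquad
\mathcal Q(A)=\frac n{2(n-2)}\Big(\tr(hAhA)-\frac{(A:h)^2}{n-2}\Big).
\]

\section{Global extremal cylinders}\label{S:3}

\begin{theorem}\label{thm:main}
Let $n\ge8$ and $T>0$. Let $\Sigma=\Sp^{n-1}$ if $n$ is even, and $\Sigma=\Sp^1\times\Sp^{n-2}$ if $n$ is odd. There exists $\gamma\in C^1(\R\times\Sigma;\R^n)$ such that $\psi(t,x)=(t,\gamma(t,x))$ has the following properties.

\smallskip
{\bf 1}. $\psi$ is a proper embedding, it is timelike at every point, and it is weakly extremal.

\smallskip
{\bf 2}. The image of $\psi$ is invariant under translation by $Te_0$.

\smallskip
{\bf 3}. If $n$ is even and $\eps>0$ is given, one can arrange that $\big||\gamma|-1\big|\le\eps$ everywhere.
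\end{theorem}

\begin{proof}
The manifolds $\Sp^7$ and $\Sp^1\times\Sp^{n-2}$ are parallelizable, and every sphere is covered by two discs. Thus Theorem \ref{thm:h} applies with $\nu=1$ if $n=8$ or $n$ is odd, and with $\nu=2$ otherwise.

On an odd-dimensional unit sphere $\Sp^{2j+1}\subset\mathbb C^{j+1}$ let $\xi(\omega)=i\omega$ be the Hopf field and $\alpha$ its dual form, and write the round metric as $\alpha^2+g_H$. The position vector $\omega$ satisfies
\begin{equation}\label{hopf}
\xi\xi\omega=-\omega,\qquad \dv(g_H^{-1}d\omega)=-2j\,\omega .
\end{equation}

{\bf Step 1.} Let $n$ be even. We take $X_0(t,\omega)=(t,\omega)$ and
\[
h_0=dt^2-2\sqrt{n+1}\,dt\,\alpha+n\,\alpha^2+(n-2)g_H ,
\]
so that
\[
h_0^{-1}=-n\,\partial_t^2-2\sqrt{n+1}\,\partial_t\,\xi-\xi^2+\tfrac1{n-2}\,g_H^{-1}.
\]
This metric is Lorentzian with constant volume density, and \eqref{harm} follows from \eqref{hopf}. We have $\tr_{h_0}g=n-1+1=n$. The form
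\[
h_0-g=2\,dt^2-2\sqrt{n+1}\,dt\,\alpha+(n-1)\alpha^2+(n-3)g_H
\]
is positive definite because $2(n-1)>n+1$. Hence $(X_0,h_0)$ is a subsolution.

{\bf Step 2.} Let $n$ be odd. We take $X_0(t,s,\omega)=(t,r(s)\omega,z(s))$, where $(r,z)$ is a small circle centred at $(1,0)$, parametrized by arclength. Then $g=-dt^2+ds^2+r^2(\alpha^2+g_H)$. Using \eqref{hopf} one checks that \eqref{harm} holds for
\begin{equation}\label{Sodd}
S=\sigma(s)\,\partial_t^2+2c_1\,\partial_t\partial_s+2c_2\,\partial_t\,\xi+\frac{2c_3}{r^2}\,\partial_s\,\xi+c_4\big(g_H^{-1}-(n-3)\xi^2\big),
\end{equation}
for any constants $c_i$ and any function $\sigma$. It remains to meet the pointwise conditions $h>g$ and $\tau=0$.

We first do so with $r$ replaced by $1$. For $\beta\le1$ let $v=(\sqrt{n-1},1,\sqrt{1+(n-3)\beta})$. Define $h^{-1}=g^{-1}-P$, where $P=(1-\beta)g_H^{-1}$ on the horizontal space and
\[
P=\beta\,v\otimes v+(1-\beta)\,\mathrm{diag}(v_1^2,v_2^2,v_3^2)
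\]
in the frame $(\partial_t,\partial_s,\xi)$. Then $S$ has the form \eqref{Sodd} and $\tr_hg=n$.

For $\beta=1$ the vector $v$ is $g$-null and $P=v\otimes v$. In that case $g^{-1}-\theta P$ is Lorentzian for all $\theta\in[0,1]$, and $\ell_{tt}=n+1$. Fix $\beta<1$ close to $1$. These tensors are still Lorentzian, $\ell_{tt}\ne0$, and now $P>0$. Differentiating $(g^{-1}-\theta P)^{-1}$ in $\theta$ gives $h>g$.

We keep the constants $c_i$ so obtained. If the circle is small, then \eqref{expand} and the implicit function theorem provide $\sigma(s)$, close to its previous value, for which $\tau=0$. The inequality $h>g$ persists, and we have a subsolution.

{\bf Step 3.} Let $X$ be given by Theorem \ref{thm:h}, and choose a smooth $g$-timelike vector field $V$ on $\M$ with $dt(V)=1$. The time component $X^0$ has timelike gradient, so $VX^0$ never vanishes. Since $X^0-t$ is bounded, $VX^0\ge c>0$. Parametrizing the integral curves of $V$ by $X^0$, we bring $X$ to the form $(t,\gamma(t,x))$ by a $C^1$ change of variables. This preserves the stationarity of the area.
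\end{proof}

\begin{remark}\rm
For $n=2$ no map satisfies {\bf 1}. Indeed, the time component of the equation says that the continuous form $*dt$ is closed. Its primitive, together with $t$, gives the orthogonal gauge of \cite{JNO}, and \cite[Corollary 3.2]{JNO} applies. Thus Theorem \ref{thm:main} concerns the same regularity class as that corollary.
\end{remark}

\begin{remark}\rm
The condition $n\ge2\nu+6$ is used only in Lemma \ref{lem:pattern}.
\end{remark}

The rest of the paper contains the proof of Theorem \ref{thm:h}. We fix a compact set $\G$ of admissible forms which contains in its interior all the forms lying between the induced metric of $X_0$ and $h_0$. Estimates stated for $\G$ also hold on a fixed small neighbourhood of $\G$. Dependence of constants on $\M$ and on the covering of $\Sigma$ is not indicated.

\section{Rigidity and correction of the metric}\label{S:4}

For a symmetric form $B$, let $\rho(B)$ be its distance from the forms of rank at most $2$. We call a smooth cylinder \emph{rigid} if $\rho(k)>0$ everywhere. For $\lambda\ge1$ we use the norms
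\[
\|f\|_{j,\lambda}=\sum_{i\le j}\lambda^{-i}\sup|\nabla^if| .
\]
In the next lemma $E$ plays the role of a flux of force, and $M$ that of a flux of torque.

\begin{lemma}\label{lem:correct}
Let $X$ be a smooth cylinder with $g\in\G$, $\|dX\|_{4,\lambda}\le K$ and $\rho(k)\ge\lambda/K$. Let $S$ be a smooth symmetric tensor, and suppose that
\[
\dv(S\,dX)=\dv E+f,\qquad X_a\wedge E^a=\dv M+\mu,
\]
with $E,f,M,\mu$ smooth on $\M$. Then there is a smooth symmetric tensor $R$ such that $\dv((S+R)\,dX)=0$ and
\[
\sup|R|\le C(K,\G)\Big(\sup|E|+\lambda\big(\|M\|_{2,\lambda}+\|f\|_{2,\lambda}+\|\mu\|_{2,\lambda}\big)\Big).
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} We reduce to $f=0$ and $\mu=0$. The operator $\nabla\Delta^{-1}$, acting on functions of mean zero, is bounded on each $C^j(\M)$, hence for $\|\cdot\|_{2,\lambda}$. Since $\int f=0$, we may add $\nabla\Delta^{-1}f$ to $E$ and include the resulting torque in $\mu$. Now $D=S\,dX-E$ is divergence free. As $S$ is symmetric and $X-te_0$ is periodic,
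\[
\int\mu=\int X_a\wedge E^a=-\int X_a\wedge D^a=-e_0\wedge\int D(dt).
\]
Thus $\int\mu=\mathrm{vol}(\M)\,e_0\wedge c$ for a vector $c$ with $|c|\le C\sup|\mu|$. Subtracting from $E$ the divergence free field $\partial_t\otimes c$, we obtain $\int\mu=0$. We then add $\nabla\Delta^{-1}\mu$ to $M$. All these changes are compatible with the stated estimate.

{\bf Step 2.} Given a smooth $Y:\M\to\R^{1+n}$, let $e_{ab}=\frac12(X_a\cdot Y_b+X_b\cdot Y_a)$. There is a unique $\Omega:\M\to\mathfrak{so}(1,n)$ such that
\begin{equation}\label{Omega}
Y_a=\Omega X_a+e_a^{\,b}X_b .
\end{equation}
We claim that $d\Omega$ can be computed from $e$ by differentiation. In this step $\nabla$ is the connection of $g$. The components of $d\Omega$ are
\[
A_{abc}=X_c\cdot(\partial_a\Omega)X_b,\qquad B_{ab}=N\cdot(\partial_a\Omega)X_b .
\]
Differentiating \eqref{Omega}, and using the symmetry of $\nabla^2Y$ and the antisymmetry of $A_{abc}$ in $b,c$, we find
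\[
A_{abc}=\nabla_be_{ac}-\nabla_ce_{ab},\qquad B_{ab}-B_{ba}=e_a^{\,c}k_{bc}-e_b^{\,c}k_{ac}.
\]
The symmetry of $\nabla^2\Omega$ gives
\begin{equation}\label{gauss}
k_{dc}B_{ab}-k_{db}B_{ac}-k_{ac}B_{db}+k_{ab}B_{dc}=\nabla_dA_{abc}-\nabla_aA_{dbc}.
\end{equation}
The left-hand side is injective on symmetric $B$. To see this, diagonalize $k$ as a bilinear form, with $k_1k_2k_3\ne0$. If the left-hand side vanishes, then $k_iB_{jl}=0$ for distinct $i,j,l$, and $k_iB_{jj}+k_jB_{ii}=0$ for $i\ne j$. The first relations make $B$ diagonal. The second give $B_{11}=B_{22}=B_{33}=0$, and then $B=0$.

Hence \eqref{gauss} can be solved for the symmetric part of $B$, by a left inverse which is smooth and homogeneous of degree $-1$ in $k$. We obtain $d\Omega=\mathcal Pe$, where in local coordinates
\[
\mathcal P=\sum_{|\beta|\le2}\lambda^{1-|\beta|}p_\beta\,\partial^\beta,\qquad \|p_\beta\|_{2,\lambda}\le C(K,\G).
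\]

{\bf Step 3.} Use the pairing $\langle\Omega,w\wedge v\rangle=v\cdot\Omega w$. By \eqref{Omega},
\begin{align*}
\int\dv(S\,dX)\cdot Y&=-\int\langle\Omega,X_a\wedge E^a\rangle-\int e_a^{\,b}\,E^a\cdot X_b\\
&=\int\langle\mathcal Pe,M\rangle-\int e_a^{\,b}\,E^a\cdot X_b=\int R:e ,
\end{align*}
where $R$ is the symmetric part of $(\mathcal P^*M)^{ac}-g^{bc}E^a\cdot X_b$. It is independent of $Y$ and satisfies the required bound. Since $\int R:e=-\int\dv(R\,dX)\cdot Y$, the lemma follows.
\end{proof}

Corrugations with null phases do not change $\tau$, so we need a separate device to reduce it. It consists of oscillations of $h$ alone.

\begin{proposition}\label{prop:trace}
There exist $\delta_*,C>0$, depending only on $\G$, with the following property. Let $(X,h)$ be harmonic, with $X$ rigid, $g,h\in\G$ and $|h-g|\le\delta_*$. Let $\sigma$ be a smooth function and $\bar\tau$ a constant such that $0<\sigma\le\tau\le\bar\tau\le\delta_*$. Then there is a harmonic pair $(X,h')$ with
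\[
|h'-h|\le C\bar\tau^{1/2},\qquad |\tau'-(\tau-\sigma)|\le C\bar\tau^{3/2}.
\]
\end{proposition}

\begin{proof}
The normal component of \eqref{harm} reads $\tr_hk=0$. If a form is a multiple of $h$ on every spacelike hyperplane, then it is a multiple of $h$. So at each point there is a spacelike hyperplane $V$ on which $k/|k|$ and $h$ are linearly independent. By compactness, the independence and the positivity of $h|_V$ can be taken uniform, with constants depending only on $\G$.

We may therefore cover $\M$ by finitely many open sets $U_i$, with multiplicity at most $n+1$, such that each $U_i$ lies in a ball carrying a function $w_i$ for which $V=\ker dw_i$ has these properties. Choose $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$. We modify $h$ on the sets $U_i$ one after another.

Suppose that the current metric, still denoted by $h$, is within $C\bar\tau^{1/2}$ of the initial one and has $|\tau|\le C\bar\tau$. We have $\ell=\frac2{n-2}h+(h-g)$. If $\delta_*$ is small, the symmetric tensors $A$ with
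\[
A\,dw_i=0,\qquad A:k=0,\qquad A:\ell=0
\]
form a smooth vector bundle over the ball, of rank $\frac{n(n-1)}2-2\ge2$. On this bundle $|A:h|\le C|h-g||A|$, and so $\mathcal Q(A)\ge c|A|^2$. Take $\mathcal Q$-orthonormal sections $A_1,A_2$, and put
\[
R_0=\sqrt{-h}\,\chi_i\,\sigma^{1/2}(A_1-\sqrt{-1}\,A_2).
\]
Since $k|_V\ne0$, the map $R\mapsto(R\,dw_i,R:k)$ is onto. Thus we can find $R_1,R_2,R_3$, compactly supported in $U_i$, with
\[
\sqrt{-1}\,R_j\,dw_i=-\nabla\!\cdot\!R_{j-1},\qquad R_j:k=0 .
\]
Here $\nabla\cdot$ is defined by the identity $\dv(R\,dX)=(\nabla\!\cdot\!R)^bX_b+(R:k)N$. The tensor
\[
R=\mathrm{Re}\sum_{j=0}^3\lambda^{-j}R_j\,e^{\sqrt{-1}\,\lambda w_i}
\]
then satisfies $\dv(R\,dX)=O(\lambda^{-1})$ in $C^2$. We remove this error by Lemma \ref{lem:correct}, applied to the fixed map $X$ with scale parameter $1$ and with $E,M,\mu$ equal to zero. We obtain a harmonic pair whose tensor is
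\[
S+\sqrt{-h}\,\chi_i\,\sigma^{1/2}(A_1\cos\lambda w_i+A_2\sin\lambda w_i)+o(1)
\]
as $\lambda\to\infty$. By \eqref{expand}, $\tau$ has decreased by $\chi_i^2\sigma+O(\chi_i^2\bar\tau^{3/2})+o(1)$. The $o(1)$ terms can be made as small as we wish, and at most $n+1$ of the $\chi_i$ are nonzero at any point. This justifies the assumption made on the current metric, and completes the proof.
\end{proof}

\section{Corrugations}\label{S:5}

\subsection{A rigid pattern of null waves}
Let $h\in\G$ be smooth. Applying the Gram--Schmidt process to fixed coframes beginning with $dt$, we obtain $h$-orthonormal coframes $\omega^1,\dots,\omega^\nu$ on open sets covering $\M$. We fix compact subsets of these sets which still cover $\M$. Near them, the coframes and their inverses are bounded in terms of $\G$.

Rational points are dense in the null cone of $\R^n=\R^{1+(n-1)}$. Hence there is a finite set $\Lambda=-\Lambda\subset\Z^n\setminus\{0\}$ of null vectors such that the matrices $m\otimes m$, $m\in\Lambda$, span the space $\mathrm{Sym}_0$ of symmetric matrices with zero Minkowski trace.

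For large $\lambda$ put $r=\kappa\lambda^{-1/2}$, where $\kappa>0$ will depend on $h$, and let $P$ be a maximal $r$-separated subset of $\M$. To each $p\in P$ we assign the index $\iota(p)$ of one of the compact sets containing it. Let $\chi_p$ be a standard cutoff at scale $r$, equal to $1$ on $B(p,r)$ and supported in $B(p,2r)$. Set $y_p^\iota=\omega^\iota(p)\circ\exp_p^{-1}$ and $y_p=y_p^{\iota(p)}$. Then $dy_p^\iota=\omega^\iota+O(r)$ on $B(p,4r)$. For $c_p\in\mathbb C^\Lambda$ define
\begin{equation}\label{zeta}
\zeta=\frac1\lambda\sum_{p\in P}\chi_p\sum_{m\in\Lambda}\mathrm{Re}\big(c_{p,m}\,e^{i\lambda\,m\cdot y_p}\big),
\end{equation}
where $m\cdot y=\sum m_ay^a$.

\begin{lemma}\label{lem:pattern}
For every $s_0>0$ there is $\eta=\eta(s_0,\G)>0$ with the following property. Given $h$ and a smooth $1$-form $\xi$ with $|\xi|\le1$, one can fix $\kappa$ and, for all large $\lambda$, choose $|c_p|\le1$, so that
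\[
\rho\big(\lambda^{-1}\nabla^2\zeta+s\,\xi\otimes\xi\big)\ge\eta\qquad\text{on }\M,\text{ for all }|s|\le s_0 .
\]
\end{lemma}

It is essential that $\eta$ does not depend on the derivatives of $h$. We postpone the proof to the end of the section.

\subsection{Adding one square to the metric}

\begin{proposition}\label{prop:step}
Let $u$ be a smooth function without critical points on an open set $U\subset\M$, let $a\in C_c^\infty(U)$, and let $K,\eps>0$. There exists $\eps'>0$ for which the following holds. Suppose that $(X,h)$ is harmonic, that $X$ is an embedding with $|dX|\le K$, that $h$, $g$ and $g+a^2du^2$ lie in $\G$, and that
\[
g^{-1}(du,du)\ge1/K,\qquad |h^{-1}(du,du)|\le\eps'\qquad\text{on }\spt a .
\]
Then there is a harmonic pair $(X',h')$, where $X'$ is a rigid embedding as close to $X$ in $C^0$ as we wish, such that
\[
|h'-h|+|g'-g-a^2du^2|\le\eps,\qquad |dX'-dX|\le C_0(|dX|)\,|a\,du|+\eps .
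\]
The increasing function $C_0$ depends only on $\G$.
\end{proposition}

\begin{proof}
Constants $C,c$ may depend on $u,a,K,\eps,\G$, but not on $\eps'$, on $\lambda$, or otherwise on $(X,h)$. The symbols $O$ and $o$ refer to $\lambda\to\infty$ and may depend on everything else. Replacing $(u,a)$ by $(Lu,a/L)$ for a large constant $L$, we may assume that
\begin{equation}\label{sep}
|du|\ge2\,|m\cdot\omega^\iota|\quad\text{on }\spt a,\text{ for all }m\in\Lambda\text{ and all }\iota .
\end{equation}

{\bf Step 1.} Near $\spt a$ put
\[
\epsilon=g^{-1}(du,du),\qquad W=\epsilon^{-1/2}dX(g^{-1}du),\qquad \varrho=\sqrt{1+\epsilon a^2}.
\]
Thus $W$ is a unit spacelike tangent vector. Denote the mean over $\theta\in\R/2\pi\Z$ by $\langle\cdot\rangle$. The function $\langle(1+\beta^2\cos^2\theta)^{-1/2}\rangle$ decreases from $1$ to $0$, with nonzero derivative with respect to $\beta^2$. It therefore equals $1/\varrho$ for $\beta=\epsilon^{1/2}a\,\Phi(\epsilon a^2)$, where $\Phi$ is smooth and positive. Let $\phi=\arctan(\beta\cos\theta)$, and define $\Gamma(x,\theta)$ by
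\[
\Gamma_\theta=\epsilon^{-1/2}\big(\varrho\cos\phi\,W+\varrho\sin\phi\,N-W\big),\qquad\langle\Gamma\rangle=0 .
\]
The right-hand side has mean zero and vanishes where $a=0$. So $\Gamma$ is smooth and periodic, and we extend it by zero.

A direct computation shows that $dX+\Gamma_\theta\otimes du$ induces the metric $g+a^2du^2$ and has unit normal $\cos\phi\,N-\sin\phi\,W$. The quantities $|a\,du|$ and $\epsilon a^2$ are bounded in terms of $\G$. Hence $\cos\phi\ge c$, $|\varrho\cos\phi-1|\le C(\G)\epsilon a^2$ and $|\varrho\sin\phi|\le C(\G)\epsilon^{1/2}|a|$, which gives
\[
|\Gamma_\theta\otimes du|\le C_0(|dX|)\,|a\,du| .
\]
The shift $\theta\mapsto\theta+\pi$ preserves the $W$-component of $\Gamma$ and reverses its $N$-component. Consequently
\begin{equation}\label{spin}
\langle\Gamma\wedge\Gamma_\theta\rangle=0 .
\end{equation}

{\bf Step 2.} We set
\[
X'=X+Z,\qquad Z=Z_1+Z_2,\qquad Z_1=\lambda^{-1}\Gamma(x,\lambda u),\qquad Z_2=b\,\zeta N,
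\]
with $\zeta$ as in \eqref{zeta}. Then $Z=O(\lambda^{-1})$ and $|dX'-dX-\Gamma_\theta\otimes du|\le Cb+o(1)$. Fix $b>0$, depending only on $u,a,K,\eps,\G$, so small that for large $\lambda$ the bound on $dX'$ holds, $|g'-g-a^2du^2|\le\eps/2$, and $N'\cdot N\ge c$.

The second fundamental form of $X'$ satisfies
\[
\lambda^{-1}k'=b\,(N'\cdot N)\big(\lambda^{-1}\nabla^2\zeta+s\,\xi\otimes\xi\big)+o(1),\qquad|s|\le C,
\]
where $\xi$ is a smooth form with $|\xi|\le1$ which is a constant multiple of $du$ on $\spt a$. Choosing $\zeta$ by Lemma \ref{lem:pattern}, we get for large $\lambda$
\begin{equation}\label{unif}
\rho(k')\ge c\lambda,\qquad\|dX'\|_{4,\lambda}\le C .
\end{equation}
For the second bound, note that a derivative which falls on an amplitude costs only $O(\lambda^{1/2})$.

The map $X'$ is injective for large $\lambda$. Indeed, if $X'(x)=X'(x')$, then $x'=\exp_xv$ with $|v|=O(\lambda^{-1})$, because $X$ is an embedding. Integrate $dX'$ along this geodesic and project along $N(x)$. Up to an error $o(|v|)$, the result is $dX(v)$ with its $W$-component multiplied by an average of $\varrho\cos\phi\ge c$. It must vanish, so $v=0$.

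{\bf Step 3.} We introduce some notation for oscillating terms. The \emph{phases} are the functions $\psi=ju$ with $j\in\Z\setminus\{0\}$, and $\psi=ju+m\cdot y_p$ with $j\in\Z$, $m\in\Lambda$, $p\in P$. An \emph{oscillation} is a family of sums $f=\sum_\psi f_\psi e^{i\lambda\psi}$ such that
\[
|\nabla^lf_\psi|=O\big(\lambda^{l/2}(1+|j|)^{-l'}\big)\quad\text{for all }l,l',
\]
where $f_\psi$ is supported in $\spt a$ if $j\ne0$, and in $\spt\chi_p$ if $\psi$ involves $y_p$. Its \emph{size} is
\[
[f]=\limsup_{\lambda\to\infty}\ \sup_\M\sum_\psi(1+|j|)^2|f_\psi| .
\]
Clearly $\|f\|_{2,\lambda}\le C[f]+o(1)$. By \eqref{sep}, $|d\psi|\ge c(1+|j|)$ on $\spt f_\psi$. Consider the identity
\[
f_\psi e^{i\lambda\psi}=\frac1\lambda\dv\Big(\frac{f_\psi\nabla\psi}{i|\nabla\psi|^2}e^{i\lambda\psi}\Big)-\frac1\lambda\dv\Big(\frac{f_\psi\nabla\psi}{i|\nabla\psi|^2}\Big)e^{i\lambda\psi}.
\]
After summation, the last term is $\lambda^{-1/2}$ times an oscillation. Applying the identity ten times, we find an oscillation $\hat f$ such that
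\begin{equation}\label{antidiv}
f=\lambda^{-1}\dv\hat f+O(\lambda^{-5}),\qquad[\hat f]\le C[f].
\end{equation}
From now on, $O(\cdot)$ is understood in the norm $\|\cdot\|_{2,\lambda}$.

{\bf Step 4.} Let $F_l=\dv(S\,dZ_l)$, so that $F:=\dv(S\,dX')=F_1+F_2$. Both $\lambda Z_l$ and $\lambda^{-1}F_l$ are oscillations, and $[\lambda Z_l]\le C$. To leading order, the amplitudes of $\lambda^{-1}F_l$ are those of $\lambda Z_l$ multiplied by $-S(d\psi,d\psi)$. Since $|S(du,du)|\le C\eps'$ and $m\cdot dy_p$ is null up to $O(r)$,
\[
[\lambda^{-1}F_1]\le C\eps',\qquad[\lambda^{-1}F_2]=0 .
\]
By \eqref{antidiv}, $F=\dv E+f$, where $E$ is an oscillation with $[E]\le C\eps'$ and $f=O(\lambda^{-4})$. The corresponding torque is
\begin{equation}\label{torque}
X'_a\wedge E^a=X_a\wedge E^a+\dv(Z\wedge E)+Z\wedge f-Z\wedge F .
\end{equation}

We examine the last term. The symmetry of $S$ gives $Z_l\wedge F_l=\dv(Z_l\wedge S\,dZ_l)$. For $l=2$,
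\[
G_2:=Z_2\wedge S\,dZ_2=b^2\zeta^2\,N\wedge S\,dN=O(\lambda^{-2}).
\]
For $l=1$, regard both sides as functions of $(x,\theta)$ and average in $\theta$. This gives $\langle Z_1\wedge F_1\rangle=\dv G_1$, where by \eqref{spin}
\[
G_1=\lambda^{-1}S\,du\,\langle\Gamma\wedge\Gamma_\theta\rangle+\lambda^{-2}\langle\Gamma\wedge S\,d_x\Gamma\rangle=O(\lambda^{-2}).
\]
The remaining terms $Z_1\wedge F_1-\langle Z_1\wedge F_1\rangle$, $Z_1\wedge F_2$ and $Z_2\wedge F_1$ are oscillations of size at most $C\eps'$, and so is $X_a\wedge E^a$. We apply \eqref{antidiv} to them and insert the result in \eqref{torque}. We obtain $X'_a\wedge E^a=\dv M+\mu$, with
\[
M=\lambda^{-1}\hat E+Z\wedge E-G_1-G_2,\qquad[\hat E]\le C\eps',\qquad\mu=O(\lambda^{-5}).
\]
In particular $\lambda\|M\|_{2,\lambda}\le C\eps'+o(1)$.

Thanks to \eqref{unif}, Lemma \ref{lem:correct} applies to $X'$ with a constant independent of $\eps'$ and $\lambda$. It yields $R$ with $\dv((S+R)\,dX')=0$ and $|R|\le C\eps'+o(1)$. Let $h'$ be the metric corresponding to $S+R$. If $\eps'$ is small and $\lambda$ is large, then $|h'-h|\le\eps/2$.
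\end{proof}

\subsection{Adding a trace free tensor}

\begin{proposition}\label{prop:stage}
Let $(X,h)$ be harmonic, where $X$ is an embedding with $|dX|\le K$. Let $Q$ be a smooth positive definite form with $\tr_hQ=0$ and $g+Q<h$, and assume that all forms between $g$ and $h$ lie in the interior of $\G$. Then for every $\eps>0$ there is a harmonic pair $(X',h')$, with $X'$ a rigid embedding, such that
\[
|X'-X|+|h'-h|+|g'-g-Q|\le\eps,\qquad|dX'-dX|\le C(K,\G)\sup|Q|^{1/2}.
\]
\end{proposition}

\begin{proof}
At a given point, a positive definite trace free form can be diagonalized in an $h$-orthonormal coframe $(\vartheta^a)$. It then reads
\[
\sum_{i=1}^{n-1}\frac{q_i}2\big((\vartheta^0+\vartheta^i)^2+(\vartheta^0-\vartheta^i)^2\big),\qquad q_i>0 .
\]
Choose null covectors whose squares form a basis of the trace free forms, and apply this to $Q$ minus a small multiple of the sum of these squares. We see that $Q$ is a combination, with positive coefficients, of a bounded number of null squares which span the trace free forms. Each of the covectors is the differential of a local solution of $h^{-1}(du,du)=0$. By the spanning property, the decomposition extends to a neighbourhood with smooth positive coefficients. Using a finite covering of multiplicity at most $n+1$, and a partition of unity by squares, we get
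\[
Q=\sum_{i=1}^Ja_i^2\,du_i^2,\qquad h^{-1}(du_i,du_i)=0\ \text{ near }\spt a_i,
\]
where the number of $a_i$ which are nonzero at any one point is bounded in terms of $n$. Note that $|a_i\,du_i|^2\le C|Q|$.

We apply Proposition \ref{prop:step} successively to $(u_i,a_i)$, with tolerances $\eps_i$ of small sum. The bound on the overlaps and the pointwise estimate in that proposition control all the differentials in advance, in terms of $K$ and $\G$. They also give the stated bound on $dX'-dX$.

The forms $g+\sum_{j<i}a_j^2du_j^2$ are smaller than $h$, so $du_i$ is spacelike for them. At the $i$-th step, the induced metric differs from this form, and the current metric differs from $h$, by at most $\sum_{j<i}\eps_j$. We choose the tolerances in the order $\eps_J,\eps_{J-1},\dots,\eps_1$. In this way $\sum_{j<i}\eps_j$ can be made small enough, in terms of the number $\eps'$ associated with $\eps_i$, for the hypotheses of the $i$-th step to hold.
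\end{proof}

It remains to construct the pattern.

\begin{proof}[Proof of Lemma \ref{lem:pattern}]
Let $\mathbb T=\R/2\pi\Z$. For $\theta\in\mathbb T^n$, the real linear map
\[
L_\theta:\mathbb C^\Lambda\to\mathrm{Sym}_0,\qquad L_\theta c=\sum_m\mathrm{Re}(c_me^{im\cdot\theta})\,m\otimes m,
\]
is onto.

{\bf Step 1.} Given $C_1$, let $\mathcal H$ be the set of maps $H(z,\theta)$ from $\bar B_1\times(\mathbb T^n)^\nu$ to the symmetric matrices, whose supremum and Lipschitz constant are at most $C_1$. Here $\bar B_1$ is the unit ball of $\R^n$. We claim that for every $\beta>0$ there is $\eta(\beta)>0$ such that, for all $H\in\mathcal H$, all vectors $|\xi|\le C_1$ and all $\iota$, some $|c|\le\beta$ satisfies
\begin{equation}\label{avoid}
\rho\big(H(z,\theta)+L_{\theta^\iota}c+s\,\xi\otimes\xi\big)\ge\eta(\beta)\qquad\text{for all }z,\theta\text{ and }|s|\le s_0 .
\end{equation}

Fix $H,\xi,\iota$. If the left-hand side vanishes somewhere, then
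\[
L_{\theta^\iota}c=\pm v\otimes v\pm w\otimes w-s\,\xi\otimes\xi-H(z,\theta)
\]
for some $v,w\in\R^n$. Using a smooth right inverse of $L_{\theta^\iota}$, we see that such $c$ lie in finitely many locally Lipschitz images of the manifold of parameters $(z,\theta,v,w,s,c')$, where $c'\in\ker L_{\theta^\iota}$. This manifold has dimension $(\nu+3)n+1+\dim\ker L$. As $n\ge2\nu+6$,
\[
(\nu+3)n+1<\frac{n(n+1)}2-1=\dim\mathrm{Sym}_0 .
\]
So these $c$ form a null set, and for some $|c|\le\beta$ the minimum of the left-hand side of \eqref{avoid} is positive. This minimum is continuous in $(H,\xi)$ and $\mathcal H$ is compact, which proves the claim.

{\bf Step 2.} Fix $p\in P$. For $x\in B(p,r)$ put $z=\exp_p^{-1}(x)/r$ and $\theta^\iota=\lambda y_p^\iota(x)$. If $\chi_{p'}$ does not vanish on this ball, then
\[
\lambda y_{p'}=\theta^{\iota(p')}+\vartheta_{p'}(z),\qquad\vartheta_{p'}=\lambda\big(y_{p'}-y_p^{\iota(p')}\big).
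\]
The Lipschitz constant of $\vartheta_{p'}$ in $z$ is at most $C(h)\lambda r^2=C(h)\kappa^2$, and we fix $\kappa$ so that it is at most $1$. In the coframe $\omega^{\iota(p)}(p)$ we then have
\[
-\lambda^{-1}\nabla^2\zeta(x)=L_{\theta^{\iota(p)}}c_p+\sum_{p'\ne p}H_{p,p'}(z,\theta)+o(1),
\]
uniformly in $p$ and in the coefficients. Here $H_{p,p'}$ is the contribution of $p'$, with its covectors frozen at $p$. It is linear in $c_{p'}$, and its supremum and Lipschitz constant are at most $C(\G)|c_{p'}|$. The number of nonzero terms is bounded. Hence every partial sum belongs to $\mathcal H$, for some $C_1=C_1(\G)$.

{\bf Step 3.} Colour $P$ with a bounded number of colours, so that points of the same colour are more than $3r$ apart. Put $\beta_1=1$, and choose the following $\beta_j$ decreasing so fast that $C_2\sum_{i>j}\beta_i\le\eta(\beta_j)/2$ for every $j$, where $C_2=C_2(\G)$ is large.

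We choose the coefficients colour by colour. If $p$ has colour $j$, we take $|c_p|\le\beta_j$ as in Step 1, with $\xi=\xi(p)$ and with $H$ equal to the sum of the contributions of the earlier colours. The other points of colour $j$ do not contribute on $B(p,r)$, and the later colours reduce the margin in \eqref{avoid} by at most one half. The balls $B(p,r)$ cover $\M$, and $\xi=\xi(p)+o(1)$ on each of them. The lemma follows, with $\eta=c(\G)\min_j\eta(\beta_j)$.
\end{proof}

\section{The iteration}\label{S:6}

\begin{proof}[Proof of Theorem \ref{thm:h}]
For an admissible $h$, the form
\[
I(h)=h+n\,\frac{dt^2}{|h^{-1}(dt,dt)|}
\]
is positive definite and $h$-trace free. Let $c_0$ be a small constant depending only on $\G$. We say that a harmonic pair $(X,h)$ is \emph{at level} $\delta$ if $X$ is a rigid embedding and
\[
|h-g-\delta I(h)|\le c_0\delta,\qquad\tfrac12c_0\delta^2\le\tau\le2c_0\delta^2 .
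\]

{\bf Step 1.} Let $\delta_1$ be small. Multiplying $h_0$ by a constant slightly larger than $1$, which preserves \eqref{harm}, we get a metric $h$ with $\tau=c_0\delta_1^2$. The form
\[
Q=h-g-\delta_1I(h)-\frac\tau nh
\]
is trace free and positive definite, and $g+Q<h$. Proposition \ref{prop:stage}, with a sufficiently small tolerance, gives a pair $(X_1,h_1)$ at level $\delta_1$. It satisfies $|h_1-h_0|\le C\delta_1^2$ and $|dX_1|\le K_1$, where $K_1$ is independent of $\delta_1$. Moreover $X_1$ is as close to $X_0$ in $C^0$ as we wish.

{\bf Step 2.} Let $(X,h)$ be at level $\delta\le\delta_1$, with $|dX|\le K_1+1$ and $|h-h_0|\le\sqrt{\delta_1}$. We apply Proposition \ref{prop:trace} with $\sigma=\tau-c_0\delta^2/16$ and $\bar\tau=2c_0\delta^2$. This gives a harmonic pair $(X,\tilde h)$ with
\[
|\tilde h-h|\le C\sqrt{c_0}\,\delta,\qquad\tilde\tau=c_0(\delta/4)^2+O(\delta^3).
\]
Next we put
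\[
Q=\tilde h-g-\frac\delta4I(\tilde h)-\frac{\tilde\tau}n\tilde h .
\]
This form is $\tilde h$-trace free and differs from $\frac34\delta I(\tilde h)$ by at most $C(\sqrt{c_0}+\delta)\delta$. If $c_0$ and $\delta_1$ are small, it is positive definite and $g+Q<\tilde h$. Proposition \ref{prop:stage}, with a tolerance much smaller than $c_0\delta^2$, now gives a pair $(X',h')$ at level $\delta/4$ such that
\[
|h'-h|\le C\delta,\qquad|dX'-dX|\le C(K_1,\G)\sqrt\delta .
\]
Again $X'$ is as close to $X$ in $C^0$ as we wish.

{\bf Step 3.} If $\delta_1$ is small enough, these bounds allow us to repeat Step 2 indefinitely. We obtain pairs $(X_q,h_q)$ at the levels $4^{1-q}\delta_1$. The maps $X_q$ converge in $C^1$ to a cylinder $X$, and the metrics $h_q$ converge uniformly. Since $h_q-g_q\to0$, their limit is the induced metric $g$ of $X$. This metric lies in $\G$ and is within $C\delta_1$ of $h_0$. Passing to the limit in the weak form of \eqref{harm}, we conclude that $X$ is a weakly extremal timelike immersion.

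Finally, let $d_q>0$ be the least distance between $X_q(x)$ and $X_q(x')$ over all $x,x'\in\M$ at distance at least $2^{-q}$. We choose the $C^0$ increments so small that $\sup|X-X_q|\le d_q/4$ for every $q$, and $\sup|X-X_0|\le\eps/2$. Then $X$ is injective on the compact manifold $\M$, hence an embedding.
\end{proof}

\end{document}
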